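\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\para}[1]{\medskip\noindent\textbf{#1.}}
\newcommand{\RR}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\T}{\mathcal T}
\newcommand{\ML}{\mathcal{ML}}
\newcommand{\PoT}{\mathcal P^1\mathcal T}
\newcommand{\PoM}{\mathcal P^1\mathcal M}
\newcommand{\QoT}{\mathcal Q^1\mathcal T}
\newcommand{\QoM}{\mathcal Q^1\mathcal M}
\newcommand{\SL}{\mathsf{SL}}
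\newcommand{\PSL}{\mathsf{PSL}}
\newcommand{\sI}{\mathsf I}
\DeclareMathOperator{\Eq}{Eq}
\DeclareMathOperator{\Dil}{Dil}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title{Polynomial mixing of the earthquake flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Thurston's earthquake flow is polynomially mixing, answering a question of Arana-Herrera and Wright. Up to logarithms, its correlations decay at the rate that the spectral gap gives for the Teichm\"uller horocycle flow, and the exponent is optimal whenever it is less than one. The main step is to show that the inverse of Mirzakhani's conjugacy, although discontinuous, is almost Lipschitz in the mean under rotations. It also follows that the stretch flow is exponentially mixing.
\end{abstract}

\maketitle

\section{Introduction}

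Fix a closed oriented surface $S$ of genus $g\ge2$. Two flows over its moduli space are defined by shearing. The earthquake flow $\Eq_t$ acts on the bundle $\PoM_g$ of hyperbolic surfaces with a measured lamination of unit length. The horocycle flow $u_t$ acts on the bundle $\QoM_g$ of unit area quadratic differentials, and is part of an action of $\SL_2\RR$. We write
\[
g_t=\begin{pmatrix}e^t&0\\0&e^{-t}\end{pmatrix},\quad
u_t=\begin{pmatrix}1&t\\0&1\end{pmatrix},\quad
v_r=\begin{pmatrix}1&0\\r&1\end{pmatrix},\quad
k_\theta=\begin{pmatrix}\cos\theta&-\sin\theta\\ \sin\theta&\cos\theta\end{pmatrix},
\]
and let $P$ be the group generated by the $g_t$ and $u_t$.

Mirzakhani found a measurable conjugacy between the two flows \cite{Mirz}. It takes the natural invariant probability measure in the Lebesgue class on $\PoM_g$, the \textbf{Mirzakhani measure}, to Masur--Smillie--Veech measure. Calderon and Farre extended it to a bijection $\cO:\PoM_g\to\QoM_g$ \cite{CF1}. Pulling back the action of $P$ gives the \textbf{stretchquake action}, whose diagonal part $\Dil_t$ extends Thurston's stretch flow \cite{Th}. By \cite{EM}, its ergodic invariant probability measures $\mu$ are exactly those for which $\nu=\cO_*\mu$ is an affine $\SL_2\RR$-invariant measure on a stratum.

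On the flat side, rates of mixing come from representation theory. Let $\Lambda$ be the bottom of the spectrum of the foliated Laplacian on rotation invariant functions of mean zero in $L^2(\nu)$, and set
\[
\beta=\beta(\mu):=1-\sqrt{1-4\min\{\Lambda,1/4\}}.
\]
Then $0<\beta\le1$. This is due to Avila--Gou\"ezel--Yoccoz and Avila--Resende for Masur--Smillie--Veech measures \cite{AGY,AR}, and to Avila--Gou\"ezel in general \cite{AG}. By Ratner's estimates \cite{Ratner}, correlations of smooth functions under $u_t$ are $O(t^{-\beta})$, up to a logarithm.

A measurable conjugacy preserves mixing but says nothing about its speed, and $\cO$ cannot be replaced by an orbifold homeomorphism \cite{AHW}. Arana-Herrera and Wright asked whether the earthquake flow is polynomially mixing \cite[Question 1.10]{AHW}. Bonnafoux showed that it is at most polynomially mixing \cite{Bonnafoux}. To our knowledge, no rate of decay had been established.

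To state the answer we need a metric. For marked pairs, put
\[
d\big((X,\lambda),(X',\lambda')\big)=\sup_\gamma\ \max\left\{\left|\log\frac{\ell_X(\gamma)}{\ell_{X'}(\gamma)}\right|,\ \left|\log\frac{\ell_X(\gamma)+i(\lambda,\gamma)}{\ell_{X'}(\gamma)+i(\lambda',\gamma)}\right|\right\},
\]
where $\gamma$ ranges over simple closed curves. This metric induces the usual topology and descends to $\PoM_g$. For $f:\PoM_g\to\RR$, let $\|f\|$ be the sum of $\sup|f|$ and the $\frac12$-H\"older constant of $f$. On compact sets, lengths and train track weights are Lipschitz for $d$. So $\|f\|$ is finite for every compactly supported function that is Lipschitz in the standard charts. Write $\Cov_\mu(f_1,f_2)=\int f_1f_2\,d\mu-\int f_1\,d\mu\int f_2\,d\mu$.

\begin{maintheorem}\label{main:mixing}
Let $\mu$ be the Mirzakhani measure, or any other ergodic stretchquake-invariant probability measure on $\PoM_g$. There is a $C>0$ such that for all $f_1,f_2$ and all $t\ge2$,
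\[
\big|\Cov_\mu(f_1\circ\Eq_t,f_2)\big|\le C\,\|f_1\|\,\|f_2\|\,\frac{(\log t)^5}{t^{\beta(\mu)}}.
\]
\end{maintheorem}

So the discontinuities of $\cO$ cost nothing in the exponent. Conversely, small eigenvalues are detected by Lipschitz functions on the hyperbolic side.

\begin{maintheorem}\label{main:sharp}
If $\beta(\mu)<1$, then there is a compactly supported Lipschitz function $f$ on $\PoM_g$ such that
\[
\limsup_{t\to\infty}\ t^{\beta(\mu)}\big|\Cov_\mu(f\circ\Eq_t,f)\big|>0.
\]
\end{maintheorem}

\begin{remark}
There are affine measures with $\beta<1$; see \cite[\S1]{AG}, where it is asked whether this happens for Masur--Smillie--Veech measures. We do not compute $\beta$ for the Mirzakhani measure. When $\beta=1$, we do not exclude decay faster than $1/t$.
\end{remark}

\begin{remark}
A bounded $a$-H\"older function $f$ is uniformly within $O(M^{-a/(1-a)})$ of the $M$-Lipschitz function $p\mapsto\inf_{p'}(f(p')+Md(p,p'))$. Theorem \ref{main:mixing} therefore gives a polynomial rate for every H\"older exponent.
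\end{remark}

Our starting point is the main idea of Calderon and Farre's paper \cite{CF2}. They proved that $\cO$ and $\cO^{-1}$ are continuous along sequences whose laminations also converge in the Hausdorff topology. They observed that within a stratum, such convergence is automatic at a differential without horizontal saddle connections, and that this suffices to transfer weak-$*$ convergence of measures. Their H\"older estimates hold in neighborhoods whose size depends on the point, and so do not directly give rates.

We prove a uniform version of this principle along the flow $v_r$. If no saddle connection of length at most $2L$ becomes horizontal between $q$ and $v_rq$, then the corresponding hyperbolic surfaces are $e^{-L}$-close, up to a factor that is polynomial in their thinness (Proposition \ref{prop:key}). The hypothesis fails with probability $O(L^2|r|)$. Taking $L$ of order $\log(1/|r|)$ leads to the following.

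\begin{maintheorem}\label{main:modulus}
Let $\nu$ be an ergodic $\SL_2\RR$-invariant probability measure on $\QoM_g$. There is a $C>0$ such that for $0<|\theta|\le1/2$ and $h\in\{u_\theta,v_\theta,k_\theta\}$,
\[
\omega(h):=\int\min\big\{1,\ d\big(\cO^{-1}(hq),\cO^{-1}(q)\big)\big\}\,d\nu(q)\le C\,|\theta|\log^2(1/|\theta|).
\]
\end{maintheorem}

Thus $f\circ\cO^{-1}$ has half a derivative in $L^2$ along the rotation group, up to a logarithm. This is just enough regularity to use the full spectral gap.

\section{Applications}

Let $\mu$ be as in Theorem \ref{main:mixing}. Functions in this section satisfy $\|f\|\le1$.

\subsection{The stretch flow}
The flow $\Dil_t$ is itself discontinuous on $\PoM_g$, but our estimates apply to it without change.

\begin{theorem}[Exponential mixing]
For $t\ge1$, we have $|\Cov_\mu(f_1\circ\Dil_t,f_2)|=O(t^5e^{-\beta t})$.
\end{theorem}
\begin{proof}
Take $h=g_t$ in Proposition \ref{prop:decay} and use \eqref{eq:N}.
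\end{proof}

\subsection{Higher order correlations}

\begin{theorem}[Mixing of all orders]
For every $n\ge2$ there is a $\kappa>0$ such that if $T=\min_{i\ne j}|t_i-t_j|\ge1$, then
\[
\int\prod_{i=1}^nf_i\circ\Eq_{t_i}\,d\mu=\prod_{i=1}^n\int f_i\,d\mu+O_n(T^{-\kappa}).
\]
The same holds for $\Dil_t$ with error $O_n(e^{-\kappa T})$.
\end{theorem}
\begin{proof}
For $\phi$ continuous and compactly supported on the stratum, and smooth along $\SL_2\RR$-orbits, let $S_m(\phi)$ be the largest supremum norm of a Lie derivative of order at most $m$. These norms satisfy the axioms N1--N4 of Bj\"orklund--Einsiedler--Gorodnik, and two-fold correlations decay polynomially by Proposition \ref{prop:decay}. Their result \cite[Theorem 1.4]{BEG} gives $m$ and $\kappa'>0$ such that
\[
\int\prod_i\phi_i\circ h_i^{-1}\,d\nu=\prod_i\int\phi_i\,d\nu+O_n\Big(\big(\min_{i\ne j}\|h_i^{-1}h_j\|\big)^{-\kappa'}\prod_iS_m(\phi_i)\Big).
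\]
If $h$ is $\epsilon$-close to the identity, then $hv_{\sqrt\epsilon}=u_av_bu_c$ with $a,b,c=O(\sqrt\epsilon)$. Since $\omega$ is subadditive, Theorem \ref{main:modulus} shows that $F_i=f_i\circ\cO^{-1}$ satisfies $\|F_i\circ h-F_i\|_{L^1}=O(\epsilon^{1/5})$. Approximate $F_i$ within $\epsilon$ in $L^1$ by a compactly supported continuous function bounded by $1$, and convolve with a bump function of width $\epsilon$ on $\SL_2\RR$. The result $\phi_i$ has $|\phi_i|\le1$, $S_m(\phi_i)=O(\epsilon^{-m})$, and $\|\phi_i-F_i\|_{L^1}=O(\epsilon^{1/5})$. Now take $\epsilon$ to be a small negative power of $T$, or of $e^T$.
\end{proof}

\subsection{Ergodic averages}

\begin{theorem}
For every $f$, every $\epsilon>0$, and $\mu$-almost every $p$,
\[
\frac1T\int_0^Tf(\Eq_tp)\,dt=\int f\,d\mu+O_{f,p,\epsilon}\big(T^{-\beta/2+\epsilon}\big).
\]
\end{theorem}
\begin{proof}
This is the dyadic argument of G\'al and Koksma. Assume $f$ has mean zero. By Theorem \ref{main:mixing}, its integral over a time interval of length $2^j$ has second moment $O(2^{j(2-\beta+\epsilon)})$. For an integer $T\le2^k$, the interval $[0,T]$ is a union of at most $k+1$ dyadic intervals. Hence $\sup_{T\le2^k}|\int_0^Tf\circ\Eq_t\,dt|$ has second moment $O(k^22^{k(2-\beta+\epsilon)})$. Apply Chebyshev's inequality and Borel--Cantelli.
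\end{proof}

\section{Outline of the paper}

Part \ref{part:prelim} recalls the conjugacy (\S\ref{sec:background}) and introduces one flat quantity that controls the thinness of both $q$ and $\cO^{-1}(q)$ (\S\ref{sec:thin}).

Part \ref{part:continuity} contains the geometry. In \S\ref{sec:holonomy} we write the holonomy of $\cO^{-1}(q)$ as an infinite product of unipotent matrices, indexed by segments of horizontal separatrices. In \S\ref{sec:proofC} we show that a small change of horizontal direction usually affects only factors that are very close to the identity. This proves Theorem \ref{main:modulus}.

In Part \ref{part:transfer} we deduce Theorem \ref{main:mixing} by expanding in Fourier series along the rotation group (\S\ref{sec:decay}). Theorem \ref{main:sharp} is proved in \S\ref{sec:sharp}, where we also need continuity of $\cO$ in the forward direction.

\part{Preliminaries}\label{part:prelim}

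\section{Background}\label{sec:background}

Until \S\ref{sec:sharp}, implicit constants depend only on $g$ and, where a measure appears, on $\nu$. Matrices carry the operator norm. We write $\PoT_g$ and $\QoT_g$ for the marked versions of $\PoM_g$ and $\QoM_g$.

\subsection{Flat surfaces}
A saddle connection $e$ of $q$ has a length $|e|$ and a period $(x_e,y_e)$, defined up to sign. The universal cover $\tilde q$ is CAT(0). Its geodesics minimize both $\int|dx|$ and $\int|dy|$ among paths with the same endpoints. Likewise, closed geodesics of $q$ realize their intersection numbers with both the vertical and the horizontal foliation.

If $\nu$ is an ergodic $\SL_2\RR$-invariant probability measure, then the Siegel--Veech formula \cite{Veech,EMas}, applied to orientation covers, gives
\begin{equation}\label{eq:SV}
\nu\{q:\ q\text{ has a saddle connection with }|x_e|\le a,\ |y_e|\le b\}=O(ab).
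\end{equation}
Call $q$ \textbf{generic} if it has no horizontal saddle connections. By \eqref{eq:SV}, almost every $q$ is generic.

\subsection{The conjugacy}
The differential $q=\cO(X,\lambda)$ has horizontal foliation equivalent to $\lambda$, and its vertical foliation is the orthogeodesic foliation of $X$ with respect to $\lambda$. Its area is $\ell_X(\lambda)$. The map $\cO$ is a $\Mod_g$-equivariant Borel isomorphism with $\cO\circ\Eq_t=u_t\circ\cO$ \cite{CF1,CF2}.

Suppose $q$ is generic. The \textbf{star} of a zero of $\tilde q$ is the union of the horizontal rays leaving it. It is convex, and if it has $p$ rays then it cuts $\tilde q$ into $p$ \textbf{sectors}. A \textbf{plaque} is the closure of a component of $\HH^2\setminus\tilde\lambda$. We use the following facts from \cite[Theorem B and \S5, in particular Proposition 5.10]{CF1}.

\begin{enumerate}
\item Every plaque is a regular ideal polygon. The projections of its center to its sides are its \textbf{basepoints}.
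\item There is a continuous equivariant \textbf{deflation map} $\cD:\HH^2\to\tilde q$. The plaques are the preimages of the stars. Centers and basepoints go to zeros, spikes correspond to rays, and sides correspond to sectors. Each leaf of $\tilde\lambda$ is mapped isometrically to a nonsingular horizontal line or to the boundary of a sector. A point of a plaque has the same image as a nearest point of its boundary.
\item The measure $|dy|$ pulls back to $\lambda$, and $|dx|$ pulls back to the length of the nearest point projection to $\tilde\lambda$. In particular, for a geodesic arc $\sigma$,
\begin{equation}\label{eq:deflate}
\int_{\cD\sigma}|dx|\le\ell(\sigma),\qquad\int_{\cD\sigma}|dy|=\lambda(\sigma).
\end{equation}
\end{enumerate}
We write $b_p$ for the length of the horocyclic arc joining the basepoints of two adjacent sides of a regular ideal $p$-gon.

Finally, a transverse geodesic arc meets $\tilde\lambda$ in a set of measure zero \cite{BS}, and on this set the direction of the leaves is a Lipschitz function.

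\section{Thin parts}\label{sec:thin}

For $q\in\QoT_g$, define
\[
\delta(q)=\min\big(\{1/2\}\cup\{|x_e|:\ e\text{ a saddle connection with }|y_e|\le1\}\big).
\]
By \eqref{eq:SV},
\begin{equation}\label{eq:thinmeasure}
\nu\{q:\delta(q)<\delta\}=O(\delta).
\end{equation}
The systole bound below is a variant of \cite[Proposition 5.1]{CF2}.

\begin{lemma}\label{lem:thin}
Let $q=\cO(X,\lambda)\in\QoT_g$ be generic, with $\delta(q)\ge\delta>0$.
\begin{enumerate}
\item Saddle connections of $q$ and closed geodesics of $X$ have length at least $\delta$. In particular, $\diam X=O(\log(1/\delta))$.
\item A ball of radius $R\ge1$ in $\HH^2$ contains $O(e^R/\delta)$ points of any $\pi_1(X)$-orbit.
\item A geodesic arc $\sigma$ of length at most $1$ has $\lambda(\sigma)=O(1/\delta)$, and every closed curve has $i(\lambda,\gamma)=O(\ell_X(\gamma)/\delta)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The claim about saddle connections is immediate. Suppose $\gamma$ is a simple closed geodesic with $\ell_X(\gamma)<\delta$. Its collar has width at least $1$, so $i(\lambda,\gamma)\le\ell_X(\lambda)=1$. Take a flat geodesic representative made of saddle connections. By \eqref{eq:deflate}, each of them has $|x_e|<\delta$ and $|y_e|\le1$, a contradiction. The diameter bound follows from the thick-thin decomposition.

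For (2), cover the ball by $O(e^R)$ balls whose diameter is less than the Margulis constant. The orbit points in one of these differ by elements of a cyclic group with translation length at least $\delta$, so there are $O(1/\delta)$ of them.

By (2), a leaf segment of length $1$ crosses $\sigma$ at most $O(1/\delta)$ times. Integrate the number of crossings over the midpoint of the segment, against the product of $\lambda$ and arclength. The total mass is $\ell_X(\lambda)=1$ and the integral is $\lambda(\sigma)$. This proves the first part of (3). For the second, cut a large power of $\gamma$ into arcs of length at most $1$.
\end{proof}

\part{Continuity in the mean}\label{part:continuity}

\section{Holonomy from horizontal separatrices}\label{sec:holonomy}

The product formula of this section is a form of Thurston's reconstruction of a hyperbolic metric from its horocyclic foliation \cite{Th}. Products of this kind appear in \cite{Bonahon}, as the slithering maps of \cite{BD}, and, in terms of flat surfaces, in Fenyes's work on the abelianization of Gaiotto--Moore--Neitzke \cite{Fenyes}. We give a proof because we also need a bound on the partial products.

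\subsection{Crossings}
Let $e$ be a non-horizontal saddle connection in $\tilde q$, oriented from $z$ to $z'$. Take the flat coordinates along $e$ in which $z=(0,0)$ and $z'=(x_e,y_e)$ with $y_e>0$.

\begin{definition}
A \textbf{crossing} of $e$ is a horizontal segment $c$ that starts at a zero, contains no other zero, and ends in the interior of $e$. Extend the coordinates along $c$. Let $d_c$ be its length, $x_c$ the abscissa of its zero, and $p_c$ the number of horizontal directions at that zero. Set $\varepsilon_c=+1$ if $c$ runs to the right and $\varepsilon_c=-1$ otherwise. The \textbf{weight} of $c$ is
\[
w_c=b_{p_c}\exp(\varepsilon_cx_c).
\]
We say $c$ is \textbf{$L$-near} if $|x_c|\le L$, and \textbf{$L$-far} otherwise.
\end{definition}

Crossings are ordered by the heights of their endpoints. If two crossings share an endpoint, their union is a horizontal saddle connection. The endpoint of $c$ has abscissa $x_c+\varepsilon_cd_c$, so
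\begin{equation}\label{eq:weight}
w_c=O\big(\exp(|x_e|-d_c)\big)\qquad\text{and}\qquad\big||x_c|-d_c\big|\le|x_e|.
\end{equation}

\begin{lemma}[Far crossings are light]\label{lem:tail}
Suppose all saddle connections of $q$ have length at least $\delta$, where $0<\delta\le1$. Two transverse straight segments of lengths $\ell,\ell'$ on $q$ meet $O((1+\ell/\delta)(1+\ell'/\delta))$ times. Consequently, $e$ has $O(|e|\delta^{-2})$ crossings with $d_c$ in any given unit interval, and
\[
\sum_{c\ L\text{-far}}w_c=O\big(|e|\,\delta^{-2}\exp(2|x_e|-L)\big).
\]
\end{lemma}
\begin{proof}
Essential loops have length at least $\delta$, and transverse segments in $\tilde q$ meet at most once. So transverse segments of length at most $\delta/3$ on $q$ meet at most once, which gives the first claim. Crossings of $e$ correspond to intersections of its projection with the horizontal separatrices of $q$, of which there are at most $12g-12$. This gives the second claim, and the third follows from \eqref{eq:weight}.
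\end{proof}

\begin{lemma}[Near crossings persist]\label{lem:persist}
Let $q_t$, $t\in[0,1]$, be a path in a stratum along which the real parts of all periods are constant and $e$ remains a saddle connection. Suppose $L\ge|x_e|$ and no $q_t$ has a horizontal saddle connection of length at most $2L$. Then $e$ is never horizontal, and following crossings continuously gives an order preserving bijection between the $L$-near crossings of $e$ on $q_0$ and on $q_1$. It preserves $\varepsilon_c$, $x_c$ and $p_c$.
\end{lemma}
\begin{proof}
The first claim is clear. A crossing persists for nearby $t$, and $x_c$ does not change because it is the real part of a period.

Consider a sequence of $L$-near crossings at times $t_n\to t$. Their lengths are at most $2L$. The lengths are also bounded below: a very short crossing would start at an endpoint of $e$, and two geodesics leaving a point of $\tilde q$ in different directions do not meet again. So a subsequence converges to a horizontal segment on $\tilde q_t$, of positive length at most $2L$, from a zero to a point of $e$. By hypothesis it contains no other zero, so it is an $L$-near crossing. Hence the $L$-near crossings form a finite covering space of $[0,1]$.

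Two of them cannot share an endpoint, since they would form a horizontal saddle connection of length $|x_c-x_{c'}|\le2L$. So their order is constant.
\end{proof}

\subsection{The product formula}
Identify $\PSL_2\RR$ with the unit tangent bundle of $\HH^2$. Acting on the right, let $a(t)$ be the geodesic flow and $J$ the reversal of a vector. Let $n_+(w)$ and $n_-(w)$ move a vector to its left by distance $w$ along its stable and unstable horocycles, respectively. These are unipotent matrices with $\|n_\pm(w)-I\|=|w|$. An ordered product $\prod A_i$ with $\sum\|A_i-I\|<\infty$ is defined as the limit of its finite subproducts.

Let $q=\cO(X,\lambda)$ be generic and let $e$ be as above. Let $l_z$ and $l_{z'}$ be the sides of plaques corresponding to the sectors in which $e$ begins and ends. Let $\sigma_e$ be the geodesic arc joining their basepoints, and $\cG_e$ the set of leaves that meet $\sigma_e$. We identify $\cG_e$ with a compact null subset of $\sigma_e$.

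The gaps of $\cG_e$ correspond to the stars separating $z$ from $z'$, and so to the crossings of $e$. The gap of $c$ is bounded by the two sides of the spike that corresponds to the ray containing $c$. We write $c<l$ if this gap comes before the leaf $l$.

For $l\in\cG_e$, the line $\cD(l)$ meets $e$ once. Continuing the coordinate $x$ along $\cD(l)$ from that point parametrizes $l$ by arclength. Let $\varphi(l)\in\PSL_2\RR$ be the tangent vector at parameter $0$.

\begin{proposition}\label{prop:product}
For every $l\in\cG_e$,
\[
\varphi(l_z)^{-1}\varphi(l)=\prod_{c<l}n_{\varepsilon_c}(w_c).
\]
Moreover, $\varphi(l)$ is based within $2\ell(\sigma_e)$ of the basepoint of $l_z$.
\end{proposition}
\begin{proof}
Let $l_c^-$ and $l_c^+$ be the leaves before and after the gap of $c$. They are forward asymptotic if $\varepsilon_c=1$ and backward asymptotic otherwise. Their basepoints both have parameter $x_c$, and are joined by a horocyclic arc of length $b_{p_c}$. So their points of parameter $x$ are joined by a horocyclic arc of length $b_{p_c}\exp(-\varepsilon_c(x-x_c))$. Taking $x=0$ gives
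\begin{equation}\label{eq:gap}
\varphi(l_c^+)=\varphi(l_c^-)\,n_{\varepsilon_c}(w_c).
\end{equation}

Let $\xi(l)$ be the parameter of the point $l\cap\sigma_e$. We claim that $\xi$ is Lipschitz on $\cG_e$. By compactness it suffices to check this near a given leaf $l_0$. Let $m_0\in l_0$ be the point with $\cD(m_0)\in e$, and let $t$ be its signed distance from $l_0\cap\sigma_e$. For $l$ near $l_0$, let $m(l)\in l$ be the point at signed distance $t$ from $l\cap\sigma_e$. This is a Lipschitz function of $l$.

Take a small disk about $m_0$. If $l_0$ bounds a plaque, take only the half-disk on the other side, which is where the nearby leaves lie. Its image under $\cD$ lies in a flat disk or half-disk on which $x$ is defined, and $x\circ\cD$ is $1$-Lipschitz by \eqref{eq:deflate}. Since $\xi(l)=x(\cD(m(l)))-t$, the claim follows. As the direction of the leaves is Lipschitz, so is $\varphi$.

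Now choose finitely many crossings $c_1<\dots<c_n<l$. By \eqref{eq:gap},
\[
\varphi(l_z)^{-1}\varphi(l)=B_0\,n_{\varepsilon_{c_1}}(w_{c_1})\,B_1\cdots n_{\varepsilon_{c_n}}(w_{c_n})\,B_n,
\]
where the $B_j$ are the increments of $\varphi$ over the subarcs of $\sigma_e$ between the chosen gaps. The total length of these subarcs tends to $0$ as we exhaust the crossings, because $\cG_e$ is null. Since $\varphi$ is Lipschitz, $\sum\|B_j-I\|\to0$. Also $\sum w_c<\infty$ by Lemma \ref{lem:tail}. The formula follows.

Finally, the increment of $\xi$ across a gap is, up to sign, the increment of a Busemann function. It is therefore at most the length of the gap. Extending $\xi$ linearly over the gaps gives a Lipschitz function on $\sigma_e$ with $|\xi'|\le1$ almost everywhere. As $\xi(l_z)=0$, we get $|\xi|\le\ell(\sigma_e)$, which proves the last statement.
\end{proof}

To each sector, associate the unit vector that is tangent to the corresponding side at its basepoint and has the plaque on its right. By Proposition \ref{prop:product}, the vectors of the initial and final sectors of $e$ differ by right multiplication by
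\[
M(e)=\Big(\prod_cn_{\varepsilon_c}(w_c)\Big)\,a(x_e)\,J.
\]
Since plaques are regular, the vectors of two sectors at the same zero differ by a \textbf{turning matrix}, which depends only on the order of the zero and the number of sectors between them.

Fix a sector at a zero $z_0$, and normalize the holonomy $\rho$ of $X$ so that the vector of this sector is $I$. If $e_1,\dots,e_n$ is a path of saddle connections from $z_0$ to $\gamma z_0$, then
\begin{equation}\label{eq:holonomy}
\rho(\gamma)=T_0\,M(e_1)\,T_1\cdots M(e_n)\,T_n,
\end{equation}
where the $T_j$ are turning matrices.

\section{Proof of continuity in the mean}\label{sec:proofC}

\begin{proposition}\label{prop:key}
There is a constant $C_{\ref{prop:key}}$, depending only on $g$, with the following property. Let $0<\delta\le1/2$, $|r|\le1$, and $L\ge C_{\ref{prop:key}}\log(1/\delta)$. Suppose that $q=\cO(X,\lambda)\in\QoT_g$ and $q'=v_rq=\cO(X',\lambda')$ are generic, that $\delta(q)\ge\delta$, and that $q$ has no saddle connection with
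\[
|x_e|\le2L\quad\text{and}\quad|y_e|\le2L|r|.
\]
Then there is a marking preserving homeomorphism $X\to X'$ with bi-Lipschitz constant at most $1+\delta^{-C_{\ref{prop:key}}}e^{-L}$.
\end{proposition}
\begin{proof}
Normalize the holonomies $\rho$ and $\rho'$ using corresponding sectors at a zero $z_0$. Let $o$ be the center of the plaque of $z_0$ for $(X,\lambda)$. Put $\Delta=\diam X+1$ and $R=2\Delta+1$. By Lemma \ref{lem:thin}, $e^R\le\delta^{-O(1)}$, and we may assume $L\ge R$. We first show that
\begin{equation}\label{eq:close}
\|\rho'(\gamma)\rho(\gamma)^{-1}-I\|\le\delta^{-O(1)}e^{-L}\qquad\text{whenever }d_{\HH^2}(o,\rho(\gamma)o)\le R.
\end{equation}

\para{Bounding partial products}
Let $\sigma$ be the geodesic from $o$ to $\rho(\gamma)o$. Let $e_1,\dots,e_n$ be the flat geodesic from $z_0$ to $z_n=\gamma z_0$, with vertices $z_j$. Comparing it with $\cD\sigma$ and using \eqref{eq:deflate} and Lemma \ref{lem:thin}(3), we get
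\begin{equation}\label{eq:lengths}
\sum_j|x_{e_j}|\le R,\qquad\sum_j|e_j|=O(R/\delta).
\end{equation}

We claim that the center $o_j$ of the plaque of $z_j$ is within $O(R)$ of $o$. Assume $0<j<n$. The flat geodesic has angle at least $\pi$ on both sides at $z_j$, and its edges are not horizontal. So it passes from one sector at $z_j$ to a different one. The star of $z_j$ is convex, so the geodesic meets it only at $z_j$, and the star separates $z_0$ from $z_n$.

Thus some $m\in\sigma$ has $\cD(m)$ on this star. The horizontal segment from $\cD(m)$ to $z_j$ minimizes $\int|dx|$. Comparing it with a path through $z_0$ shows that its length is at most $2R$. So $m$ is within $2R+O(1)$ of $o_j$, proving the claim.

It follows that $\ell(\sigma_{e_j})=O(R)$ for every $j$. Expand \eqref{eq:holonomy} as a single ordered product. By Proposition \ref{prop:product}, each of its partial products is a unit vector based within $O(R)$ of $o$. The partial products and their inverses therefore have norm at most $B=e^{O(R)}\le\delta^{-O(1)}$.

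\para{Comparing the two products}
Along the path $v_{tr}q$, $0\le t\le1$, real parts of periods are constant, and by hypothesis there is never a horizontal saddle connection of length at most $2L$. So Lemma \ref{lem:persist} applies to each $e_j$. The expansions \eqref{eq:holonomy} of $\rho(\gamma)$ and $\rho'(\gamma)$ thus have the same turning matrices, the same factors $a(x_{e_j})J$, and the same factors from $L$-near crossings, all in the same order.

We index both products by one ordered set. Between two consecutive common factors, list first the $L$-far crossings on $q$ and then those on $q'$, inserting identity matrices where needed. This gives $\rho(\gamma)=\prod A_i$ and $\rho'(\gamma)=\prod A_i'$. Since $v_r$ changes lengths by at most a factor of $2$, Lemma \ref{lem:tail} and \eqref{eq:lengths} give
\[
\eta:=\sum_i\|A_i'A_i^{-1}-I\|\le\delta^{-O(1)}e^{-L}.
\]
Let $\Pi_i=\prod_{j<i}A_j$. The identity
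\[
\rho'(\gamma)\rho(\gamma)^{-1}=\prod_i\Pi_i\,(A_i'A_i^{-1})\,\Pi_i^{-1}
\]
holds for finite products by telescoping, and passes to the limit. The left side is therefore within $\exp(B^2\eta)-1$ of $I$. This proves \eqref{eq:close} once $C_{\ref{prop:key}}$ is large enough.

\para{Building the map}
Use the hyperboloid model $\HH^2\subset\RR^{2,1}$, and let $\operatorname{pr}$ be the radial projection to $\HH^2$. Choose a smooth $\psi:\HH^2\to[0,1]$ with $|\nabla\psi|\le2$ that equals $1$ on the ball $B(o,\Delta)$ and is supported in $B(o,\Delta+1)$. Set
\[
\psi_\gamma=\frac{\psi\circ\rho(\gamma)^{-1}}{\sum_{\gamma'}\psi\circ\rho(\gamma')^{-1}},\qquad
\Phi(m)=\operatorname{pr}\Big(\sum_\gamma\psi_\gamma(m)\,\rho'(\gamma)\rho(\gamma)^{-1}m\Big).
\]
The denominator is at least $1$, and $\Phi\circ\rho(\gamma)=\rho'(\gamma)\circ\Phi$ for all $\gamma$.

On $B(o,\Delta)$, only elements as in \eqref{eq:close} contribute, and there are at most $\delta^{-O(1)}$ of them by Lemma \ref{lem:thin}(2). On this ball, the gradients of the $\psi_\gamma$, the coordinates in $\RR^{2,1}$, and the distortion between the Euclidean and hyperbolic metrics are all at most $\delta^{-O(1)}$. Since $\sum\psi_\gamma=1$, it follows that $\Phi$ is $\delta^{-O(1)}e^{-L}$-close to the identity in $C^1$ there.

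So $D\Phi$ distorts lengths by a factor of at most $1+\delta^{-O(1)}e^{-L}$ on $B(o,\Delta)$, and by equivariance everywhere. Thus $\Phi$ descends to a covering $X\to X'$. It is an isomorphism on fundamental groups, hence a homeomorphism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main:modulus}]
We may assume the parameters are small. First take $h=v_r$. Apply Proposition \ref{prop:key} with $\delta=|r|$ and $L=(C_{\ref{prop:key}}+1)\log(1/|r|)$. By \eqref{eq:SV} and \eqref{eq:thinmeasure}, its hypotheses fail on a set of measure $O(|r|L^2)$. Off this set, $X$ and $X'$ are $(1+|r|)$-bi-Lipschitz. Moreover, $v_r$ preserves flat geodesics and replaces $dy$ by $dy+r\,dx$, so \eqref{eq:deflate} gives
\[
|i(\lambda',\gamma)-i(\lambda,\gamma)|\le|r|\,\ell_X(\gamma)
\]
for every $\gamma$. Hence $d((X,\lambda),(X',\lambda'))=O(|r|)$, and $\omega(v_r)=O(|r|\log^2(1/|r|))$.

Next take $h=u_t$. An earthquake for time $t$ changes the length of $\gamma$ by at most $|t|\,i(\lambda,\gamma)$ \cite{Kerckhoff}, and leaves $\lambda$ unchanged. By Lemma \ref{lem:thin}(3), the integrand in $\omega(u_t)$ is $O(\min\{1,|t|/\delta(q)\})$. By \eqref{eq:thinmeasure}, $\omega(u_t)=O(|t|\log(1/|t|))$.

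Finally, invariance of $\nu$ gives $\omega(hh')\le\omega(h)+\omega(h')$, and
\[
k_\theta=u_{-\tan(\theta/2)}\,v_{\sin\theta}\,u_{-\tan(\theta/2)}.\qedhere
\]
\end{proof}

\part{Transporting rates of mixing}\label{part:transfer}

\section{Decay of correlations}\label{sec:decay}

\subsection{Matrix coefficients}
Every nontrivial irreducible unitary representation of $\SL_2\RR$ is tempered or belongs to the complementary series $\pi_s$, $0<s<1$. The latter has a rotation invariant vector with Laplace eigenvalue $(1-s^2)/4$. So only parameters $s\le1-\beta$ occur in $L^2(\nu)$.

We use the standard model of $\pi_s$ on even functions on $\RR^2\setminus\{0\}$ that are homogeneous of degree $-1-s$. The functions $\mathbf e_n$ that restrict to $e^{in\theta}$ on the unit circle, for $n$ even, form an orthogonal basis with $\|\mathbf e_n\|^2\asymp_s(1+|n|)^{-s}$.

For $F\in L^2(\nu)$, write $F=\sum_nF_n$, where $F_n\circ k_\theta=e^{in\theta}F_n$. The following bound is known (see \cite{CHH,Shalom}). We recall the argument because its uniformity in $m$ and $n$ is essential.

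\begin{lemma}\label{lem:Ktypes}
If $F,G\in L^2(\nu)$ have mean zero, then for all $m,n$ and all $h\in\SL_2\RR$,
\[
|\langle F_n\circ h,G_m\rangle|=O\big(\|h\|^{-\beta}(1+\log\|h\|)\,\|F_n\|_{L^2}\|G_m\|_{L^2}\big).
\]
\end{lemma}
\begin{proof}
By the direct integral decomposition and Cauchy--Schwarz, it suffices to prove a uniform bound in irreducible representations. Let $\Xi_s(h)$ be the average of $|h^{-1}v|^{-1-s}$ over unit vectors $v\in\RR^2$. Then
\[
\Xi_s(h^{-1})=\Xi_s(h)\le\|h\|^s\,\Xi_0(h)=O\big(\|h\|^{s-1}(1+\log\|h\|)\big).
\]
In a tempered representation, matrix coefficients of unit eigenvectors of the rotation group are bounded by $\Xi_0$ \cite{CHH}.

In $\pi_s$, every Fourier coefficient of $\pi_s(h)\mathbf e_n$ on the circle is at most $\Xi_s(h)$ in absolute value. So $|\langle\pi_s(h)\mathbf e_n,\mathbf e_m\rangle|\le\Xi_s(h)\|\mathbf e_m\|^2$. By unitarity the same holds with $\|\mathbf e_n\|^2$ on the right, and hence with $\|\mathbf e_n\|\|\mathbf e_m\|$.
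\end{proof}

\subsection{Half a derivative is enough}
Define
\[
N(F)=\|F\|_{L^2}+\sup_{0<\theta\le1/2}\frac{\|F\circ k_\theta-F\|_{L^2}}{\theta^{1/2}\log(1/\theta)},\qquad
\|F\|_{H^\alpha}^2=\sum_n(1+|n|)^{2\alpha}\|F_n\|_{L^2}^2.
\]
Since $|f(p)-f(p')|^2\le4\|f\|^2\min\{1,d(p,p')\}$, Theorem \ref{main:modulus} gives
\begin{equation}\label{eq:N}
N(f\circ\cO^{-1})=O(\|f\|).
\end{equation}

\begin{proposition}\label{prop:decay}
For $\alpha<1/2$ we have $\|F\|_{H^\alpha}=O_\alpha(N(F))$. For real $F,G$ and all $h\in\SL_2\RR$,
\[
|\Cov_\nu(F\circ h,G)|=O\big(\|h\|^{-\beta}(1+\log\|h\|)^5\,N(F)N(G)\big).
\]
\end{proposition}
\begin{proof}
Assume $N(F),N(G)\le1$. If $\theta=2^{-j-1}$ and $2^j\le|n|<2^{j+1}$, then $|e^{in\theta}-1|$ is bounded below. Hence
\[
\sum_{2^j\le|n|<2^{j+1}}\|F_n\|_{L^2}^2=O\big((j+1)^22^{-j}\big),
\]
which proves the first claim. By Cauchy--Schwarz it also gives, for $k\ge1$,
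\[
\sum_{|n|<2^k}\|F_n\|_{L^2}=O(k^2),\qquad\Big\|\sum_{|n|\ge2^k}F_n\Big\|_{L^2}=O(k2^{-k/2}).
\]
The same holds for $G$. Subtract the means and apply Lemma \ref{lem:Ktypes} to the frequencies below $2^k$. This bounds the covariance by
\[
O\big(k^4\|h\|^{-\beta}(1+\log\|h\|)+k2^{-k/2}\big).
\]
Take the least $k\ge1$ with $2^k\ge\|h\|^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main:mixing}]
Apply Proposition \ref{prop:decay} to $f_1\circ\cO^{-1}$ and $f_2\circ\cO^{-1}$ with $h=u_t$. Then use \eqref{eq:N} and $\|u_t\|\asymp t$.
\end{proof}

\section{Optimality of the exponent}\label{sec:sharp}

Assume now that $\beta<1$, and put $s=1-\beta$. Let $\cQ^1$ be the stratum carrying $\nu$. Fix $\alpha$ with
\[
\tfrac12\max\{s,1-s\}<\alpha<\tfrac12.
\]
As in the work of Flaminio and Forni \cite{FF}, slow decay is detected by a horocycle invariant distribution. We must show that it does not vanish on every function of the form $f\circ\cO^{-1}$.

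\subsection{An invariant distribution}

\begin{lemma}\label{lem:distribution}
There is a linear functional $\sI$, bounded for $\|\cdot\|_{H^\alpha}$, with the following properties.
\begin{enumerate}
\item Each element of $P$ multiplies $\sI$ by a positive constant.
\item $\sI$ does not vanish on $C_c^\infty(\cQ^1)$.
\item If $F\in H^\alpha$ is real and $\sI(F)\ne0$, then $\limsup_{t\to\infty}t^\beta|\Cov_\nu(F\circ u_t,F)|>0$.
\end{enumerate}
\end{lemma}
\begin{proof}
The spectrum of the Laplacian below $1/4$ consists of isolated eigenvalues \cite{AG}. So $L^2(\nu)$ contains a copy of $\pi_s$. Given $F$, let $\phi$ be its orthogonal projection to this copy, viewed as a homogeneous function. Set $\phi^*(x)=\phi(x,1)$ and $\sI(F)=\int_\RR\phi^*$. Restricting $\phi$ to the unit circle, we have
\[
\int_\RR|\phi^*(x)|\,dx=\int_0^\pi|\phi(\theta)|\,(\sin\theta)^{s-1}\,d\theta.
\]
If $F\in H^\alpha$, then $\phi$ lies in the Sobolev space of order $\alpha-s/2>0$ on the circle. This embeds in $L^p$ for $1/p=(1+s)/2-\alpha$. Since $1/p<s$, H\"older's inequality gives $\|\phi^*\|_{L^1}=O(\|F\|_{H^\alpha})$. So $\sI$ is bounded.

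The group $P$ acts on $\phi^*$ by translations and rescalings, which gives (1). For (2), take a rotation invariant $F\in C_c^\infty(\cQ^1)$ that is not orthogonal to $\mathbf e_0$. Then $\phi$ is a nonzero multiple of the positive function $\mathbf e_0$.

For (3), recall that the squared norm in $\pi_s$ is a constant multiple of $\int|\widehat{\phi^*}(\xi)|^2|\xi|^{-s}\,d\xi$. The function $\widehat{\phi^*}$ is continuous and does not vanish at $0$. Projecting to $\pi_s$, we find $c,c'>0$ such that for large $T$,
\[
\Big\|\frac1T\int_0^TF\circ u_t\,dt-\int F\,d\nu\Big\|_{L^2}^2\ge c\int_{|\xi|\le1/T}|\xi|^{-s}\,d\xi= c'\,T^{-\beta}.
\]
If the covariance were $o(t^{-\beta})$, the left side would be $o(T^{-\beta})$, because $\beta<1$.
\end{proof}

\subsection{Approximating flat observables}
Let $\cR\subset\PoT_g$ be the set of pairs whose image under $\cO$ is a generic differential lying over $\cQ^1$.

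\begin{lemma}\label{lem:homeo}
The restriction of $\cO$ to $\cR$ is a homeomorphism onto its image.
\end{lemma}
\begin{proof}
The inverse is continuous by \cite[Theorem 15.6]{CF2}. Suppose $(X_n,\lambda_n)\to(X,\lambda)$ in $\cR$. By \cite[Theorem A]{CF2}, the images converge provided that the supports of the $\lambda_n$ converge to that of $\lambda$ in the Hausdorff topology.

Let $\lambda_\infty\supset\lambda$ be the Hausdorff limit of a subsequence. Along a further subsequence, the regular polygons of $X_n\setminus\lambda_n$ converge to distinct components of $X\setminus\lambda_\infty$. These have full area, so they are all the components. Thus $\lambda_\infty$ and $\lambda$ have the same number of complementary components. A leaf of $\lambda_\infty\setminus\lambda$ would be a diagonal of a polygon and would increase this number. So $\lambda_\infty=\lambda$.
\end{proof}

\begin{proposition}\label{prop:approx}
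Every generic $q_0$ in the support of $\nu$ has a neighborhood $U\subset\cQ^1$ such that each real $F\in C_c^\infty(U)$ is an $H^\alpha$-limit of functions $f\circ\cO^{-1}$, with $f$ Lipschitz and compactly supported.
\end{proposition}
\begin{proof}
We work near a lift of $q_0$ to $\QoT_g$, and push compactly supported functions down by summing over $\Mod_g$. This changes the estimates below by bounded factors. Constants may depend on $q_0$ and $F$, but not on the large parameter $L$.

\para{Coordinates}
Triangulate $q_0$ by saddle connections. None of the edges is horizontal. Their periods give coordinates $q(x,y)$ on the stratum, without normalizing area. Here $x$ and $y$ range over small balls $B\ni x_0$ and $B'\ni y_0$ in the weight space $W$ of the dual train track. The horizontal lamination $\lambda(y)$ is the one with weights $y$.

The piecewise affine map $q(x,y)\to q(x',y)$ preserves the horizontal foliation. So genericity depends only on $y$, as do the ordered sets of crossings of the edges. Let $Y\subset B'$ be the set of generic $y$. For $y\in Y$, write $\cO^{-1}(q(x,y))=(X(x,y),\lambda(y))$.

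Let $c_0>0$ be a lower bound for the lengths of saddle connections in this chart. By Lemma \ref{lem:tail}, a horizontal segment of length $\ell$ crosses $O(1+\ell)$ edges. So a horizontal saddle connection of length at most $2L$ on any $q(x_0,y)$ has period $(m(x_0),m(y))$, where the linear functional $m$ on $W$ is an integer combination of edge weights with coefficients $O(L)$. It satisfies $m(y)=0$ and $|m(x_0)|\ge c_0$.

Let $\mathcal A_L$ be the set of functionals that arise in this way. It has at most $L^{O(1)}$ elements. The components of $B'\setminus\bigcup_{m\in\mathcal A_L}\ker m$ are convex, and we call them \textbf{cells}.

\para{Dependence of the holonomy on $y$}
Let $y\in Y$ and let $c$ be a crossing of an edge, of length $d_c$ on $q(x_0,y)$. As above, $x_c$ is a linear function of $x$ with norm $O(1+d_c)$. By \eqref{eq:weight}, there is a complex ball about $x_0$, independent of $y$ and $c$, on which $|w_c|=O(e^{-d_c/2})$.

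Fix $\gamma\in\pi_1(S)$ and represent it by a path of edges. By \eqref{eq:holonomy} and Lemma \ref{lem:tail}, the holonomy $\rho_{x,y}(\gamma)$ extends holomorphically in $x$ to this ball, and is bounded uniformly in $y\in Y$.

Suppose that $q(x_0,\cdot)$ has no horizontal saddle connection of length at most $2L$ along the segment between $y,y'\in Y$. Lemma \ref{lem:persist} then matches the $L$-near crossings at $(x_0,y)$ and $(x_0,y')$. Matched crossings are homotopic, so they define the same function $w_c$ of $x$. Estimating the remaining factors gives
\begin{equation}\label{eq:cell}
\|\rho_{x,y}(\gamma)-\rho_{x,y'}(\gamma)\|=O_\gamma(e^{-L/2})
\end{equation}
on the complex ball. This applies when $y$ and $y'$ lie in the same cell. Since $q_0$ is generic, it also applies for any given $L$ when $y'=y_0$ and $y$ is close enough to $y_0$. By Cauchy's estimates, $\rho_{\cdot,y}(\gamma)\to\rho_{\cdot,y_0}(\gamma)$ in $C^1$ near $x_0$ as $y\to y_0$ in $Y$.

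\para{Recovering periods}
The map $x\mapsto X(x,y_0)$ is an immersion. To see this, add diagonals to $\lambda(y_0)$ to make it maximal. For an edge $e$ from $z$ to $z'$, the number $x_e$ is the signed distance between the basepoints of $l_z$ and $l_{z'}$ after transport along horocycles. Since the plaques are regular, it agrees, up to sign and an additive constant, with the shear between the two triangles adjacent to these leaves. Shears are real-analytic functions on $\T_g$ \cite[Theorem A]{Bonahon}, so the map has a smooth left inverse.

Differentials of length functions span the cotangent spaces of $\T_g$. We may therefore choose $\dim W$ curves whose squared traces define a map $\Theta$ on $\T_g$ for which $\Theta(X(\cdot,y_0))$ has invertible derivative at $x_0$. Shrink $B$ and $B'$. By the $C^1$ convergence above, the maps $\Theta(X(\cdot,y))$, $y\in Y$, are then uniformly bi-Lipschitz on $B$. Together with \eqref{eq:cell}, this shows that for $y,y'\in Y$ in the same cell,
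\begin{equation}\label{eq:recover}
\|x-x'\|=O\big(\|\Theta(X(x,y))-\Theta(X(x',y'))\|+e^{-L/2}\big).
\end{equation}
On this chart $\Theta$ is Lipschitz for $d$. So is $y$, because intersection numbers with finitely many curves give an injective piecewise linear function of $y$.

\para{Smoothing}
By Lemma \ref{lem:homeo}, there is a small ball about $\cO^{-1}(q_0)$ whose intersection with $\cR$ is mapped into the chart. Choose $U$ so that the preimages of its generic points lie in the concentric ball of half the radius. Let $\eta=L^{-n}$, with $n$ to be fixed below, and put
\[
\chi_L(y)=\min\Big\{1,\ \eta^{-1}\min_{m\in\mathcal A_L}|m(y)|\Big\},\qquad G_L=(\chi_LF)\circ\cO:\cR\to\RR.
\]
The function $\chi_L$ is $O(L/\eta)$-Lipschitz. We claim that for some $K=O(L/\eta)$ and all $p,p'\in\cR$,
\[
|G_L(p)-G_L(p')|\le K\,d(p,p')+O(e^{-L/2}).
\]
We may assume $G_L(p)\ne0$. If $p'$ is outside the larger ball, then $d(p,p')$ is bounded below and the claim is clear. Otherwise both points are in the chart. If $y$ and $y'$ lie in the same cell, use \eqref{eq:recover}. If they do not, then $\chi_L$ vanishes somewhere on the segment between them, so $\chi_L(y)$ and $\chi_L(y')$ are both $O(L\|y-y'\|/\eta)$. This proves the claim.

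Hence $p\mapsto\inf_{p'\in\cR}(G_L(p')+Kd(p,p'))$ is $K$-Lipschitz on $\PoT_g$ and is within $O(e^{-L/2})$ of $G_L$ on $\cR$. Multiply it by a fixed compactly supported Lipschitz cutoff equal to $1$ on the smaller ball. We obtain functions $f_L$ with
\[
\|f_L\|\le L^{O(1)},\qquad\|f_L\circ\cO^{-1}-\chi_LF\|_{L^2}=O(e^{-L/2}).
\]
Fix $\alpha'\in(\alpha,1/2)$. Both $f_L\circ\cO^{-1}$ and $\chi_LF$ have $H^{\alpha'}$ norm at most $L^{O(1)}$: the first by \eqref{eq:N} and Proposition \ref{prop:decay}, and the second because it is $O(L/\eta)$-Lipschitz. By interpolation, their difference tends to $0$ in $H^\alpha$.

It remains to treat $(1-\chi_L)F$. By \cite{EM}, if the chart is small enough then $\nu$ is induced in it by Lebesgue measures on finitely many subspaces $V\times V\subset W\times W$, each containing $(x_0,y_0)$. Since $x_0\in V$ and $|m(x_0)|\ge c_0$, the norm of $m|_V$ is bounded below for $m\in\mathcal A_L$. So $\{|m(y)|<\eta\}$ has measure $O(\eta)$.

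Thus $(1-\chi_L)F$ is bounded, is $O(L/\eta)$-Lipschitz, and vanishes off a set of measure $O(\eta|\mathcal A_L|)$. Interpolating between $L^2$ and $H^1$ gives
\[
\|(1-\chi_L)F\|_{H^\alpha}^2=O\big(|\mathcal A_L|\,L^{2\alpha}\eta^{1-2\alpha}\big).
\]
Since $\alpha<1/2$, this tends to $0$ if $n$ is chosen large enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main:sharp}]
By Lemma \ref{lem:distribution}, $\sI$ is a nonzero distribution on $\cQ^1$. Its support is a closed $P$-invariant subset of the support of $\nu$. Closures of $P$-orbits are $\SL_2\RR$-invariant \cite[Theorem 2.1]{EMM}, so the support contains an orbit of the rotation group, and hence a generic point $q_0$.

Take $U$ as in Proposition \ref{prop:approx} and a real $F\in C_c^\infty(U)$ with $\sI(F)\ne0$. Since $\sI$ is continuous on $H^\alpha$, some compactly supported Lipschitz $f$ has $\sI(f\circ\cO^{-1})\ne0$. Lemma \ref{lem:distribution}(3) completes the proof.
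\end{proof}

\end{document}
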